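\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cent}{\mathrm C}
\newcommand{\NNN}{\mathrm N}
\newcommand{\Z}{\mathrm Z}
\newcommand{\R}{\mathrm R}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
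\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\newcommand{\w}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ph}{\varphi}

\title{The Hung--Tiep Conjecture on Degrees and Conductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the degree of an irreducible character of a finite group is at least the index of its field of values in the smallest cyclotomic field containing it. This was conjectured by Hung and Tiep \cite{HT}. We introduce a criterion on Galois conjugates of extended characters and apply it to quasi-simple groups, adapting the multiplicity one argument of Sp\"ath \cite{Sp}. We also obtain the eigenvalue conjecture of Boltje--Kleshchev--Navarro--Tiep for all characters whose field of values has a Galois group with cyclic odd part.
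\end{abstract}
\maketitle

\section{Introduction}
For an irreducible complex character $\chi$ of a finite group let $\QQ(\chi)$ be its field of values. The conductor $c(\chi)$ is the least $n$ such that $\QQ(\chi)$ lies in the $n$-th cyclotomic field $\QQ_n$. A conjecture of Hung and Tiep \cite{HT} predicts the inequality
\[ |\QQ_{c(\chi)}:\QQ(\chi)|\leq \chi(1). \]
For solvable groups the index even divides the degree, by a theorem of Cram \cite{Cr}. The characters of degree $3$ of $\mathfrak A_5$ show that divisibility fails in general.

The inequality is known for characters of degree at most $3$ \cite{HT}, for characters of prime degree \cite{HTZ} and for some families of groups, see the survey \cite{Hu}. To our knowledge it has not been reduced to simple groups. We prove it here, using the classification of finite simple groups.

\begin{theorem}\label{main}
Every irreducible character $\chi$ of a finite group satisfies $|\QQ_{c(\chi)}:\QQ(\chi)|\leq \chi(1)$.
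\end{theorem}

The bound is attained for every abelian number field $K$. If $K$ has conductor $n$, a faithful linear character of the cyclic group $C_n$ induces to an irreducible character of $C_n\rtimes\Gal(\QQ_n/K)$ with field $K$, compare \cite{FG}. So the least degree of an irreducible character with field of values $K$ is exactly $|\QQ_n:K|$.

Boltje, Kleshchev, Navarro and Tiep conjectured that in a representation affording $\chi$ some element has an eigenvalue of order $c(\chi)$, and proved this for solvable groups, see \cite{BKNT} and \cite{BN}. Such an eigenvalue gives the inequality, since its conjugates over $\QQ(\chi)$ are eigenvalues too. We do not prove their conjecture in general, but we obtain the following case without the classification.

\begin{theorem}\label{eigen}
Let $\chi$ be an irreducible character of a finite group such that the Sylow subgroups of odd order of $\Gal(\QQ(\chi)/\QQ)$ are cyclic. Then in a representation affording $\chi$ some element has an eigenvalue of order $c(\chi)$.
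\end{theorem}

The difficulty in an inductive proof is that an extension of a character can be ramified at primes where the character itself is not. Here we use the method of \cite{Sp}. There, Clifford theory is encoded in the linear characters by which automorphisms multiply an extension, and an invariant Gelfand--Graev character with a constituent of multiplicity one splits the stabiliser into two parts that can be treated separately. We apply this with Galois automorphisms in place of group automorphisms. It leads to the condition in Definition \ref{sep}, which only concerns Galois automorphisms of odd order. Those of $2$-power order are handled for all finite groups at once by a congruence modulo $2$, see Proposition \ref{parity}.

In Section \ref{sec3} we show that a character of a quasi-simple group satisfies this condition or is Lusztig induced in an equivariant way. The ingredients are the basic sets of Geck and Hiss, the invariant generalised Gelfand--Graev characters of Cabanes and Sp\"ath \cite{CS}, and restriction of scalars for Deligne--Lusztig varieties as used by Digne \cite{Di} and Ruhstorfer \cite{Ru}.

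\section{Criterion for the degree bound}
In this section we replace the inequality by a statement on cosets that is suited to induction, and describe a minimal counterexample.

\begin{notation}
For a prime $r$ we write $x_r$ and $x_{r'}$ for the $r$-part and the $r'$-part of a positive integer or of an element of finite order. The group of linear characters of a finite group $A$ is $\Lin(A)$, and stabilisers are written as subscripts. We use Gallagher's theorem \cite[6.17]{Isa} without further mention.

Let $\cG=\Gal(\QQ^{\rm ab}/\QQ)=\prod_r I_r$, where $I_r\cong\ZZ_r^\times$ fixes the roots of unity of order prime to $r$. Let $J_r\leq I_r$ consist of the elements of finite odd order, and put $J=\prod_rJ_r$. Note that $J_r=1$ for $r\leq5$. An element \emph{moves} an object if it does not fix it.

The pairs $(\la,\si)\in\Lin(A)\rtimes\cG$ act on the characters of every subgroup $H\leq A$ by $\psi\mapsto\la|_H\,\psi^\si$. Let $\cS(\chi)$ be the stabiliser of $\chi\in\Irr(A)$. Given $x\in A$, these pairs also act on the roots of unity by $\zeta\mapsto\la(x)\zeta^\si$. We denote by $d(\chi,x,\zeta)$ the length of the $\cS(\chi)$-orbit of $\zeta$.
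\end{notation}

\begin{defi}
Let $N\lhd A$ be finite groups, $\chi\in\Irr(A)$ and $g\in A$. We call $(A,N,\chi,g)$ \emph{admissible} if $\chi|_N$ is irreducible and $A/N$ is the direct product of $\langle g_{2'}N\rangle$ and a $2$-group. A pair $(x,\zeta)$, where $x\in Ng$ and $\zeta$ is a root of unity, is \emph{good} for this quadruple if
\begin{enumerate}
\item[(G1)] the order of $\zeta$ is divisible by $n:=c(\chi)_{2'}\cdot c(\chi|_{N\langle g\rangle})_2$,
\item[(G2)] $\la\chi=\chi$ for every $\la\in\Lin(A)$ with $\la^2=1$ and $\Cent_A(x_{2'})\leq\ker\la$, and
\item[(G3)] $d(\chi,x,\zeta)\leq\chi(1)$.
\end{enumerate}
\end{defi}

These notions depend on $g$ only through the coset $Ng$. If $\zeta$ is an eigenvalue of $x$ in a representation affording $\chi$, then so is every member of its orbit, and (G3) holds. We shall prove that good pairs always exist.

\subsection{Test automorphisms}\label{test}
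For an admissible quadruple put $\chi^{(r)}=\chi$ if $r$ is odd, and $\chi^{(2)}=\chi|_{N\langle g\rangle}$. Let $\pi$ be the set of prime divisors of $n$. For $r\in\pi$ the group $\Gamma_r$ of those elements of $I_r$ that fix $\QQ_{n/r}$ has a non-trivial image in $\Gal(\QQ(\chi^{(r)})/\QQ)$. We choose a prime $\ell(r)$ dividing the order of this image, with $\ell(r)=2$ whenever possible. We then choose $\si_r$ in the Sylow pro-$\ell(r)$ subgroup of $\Gamma_r$ whose image has order $\ell(r)$. If $r^2\mid n$ then $\ell(r)=r$, and if $\ell(r)\notin\{2,r\}$ then $\si_r\in J_r$.

A root of unity that is moved by all $\si_r$ ($r\in\pi$) satisfies (G1). Conversely, if $\zeta$ satisfies (G1), then for any prime $r$ every $\si\in I_r$ that moves $\chi^{(r)}$ also moves $\zeta$.

\subsection{Linear characters associated to Galois automorphisms}\label{delta}
Let $\cD$ be a representation of a finite group $M$ affording $\ph\in\Irr(M)$, and let $\si\in(I_r)_\ph$. For $\alpha\in\Aut(M)_\ph$ choose a matrix $a$ of finite order with $a\cD(m)a^{-1}=\cD(\alpha(m))$ for all $m\in M$. The natural character of the finite group $\langle\cD(M),a\rangle$ is irreducible on $\cD(M)$. Hence $\si$ multiplies the non-zero function $m\mapsto\tr(\cD(m)a)$ by a root of unity, and we let $\delta_\si(\alpha)$ be its $r'$-part. This does not depend on $a$, because $z^\si z^{-1}$ is an $r$-element for every root of unity $z$.

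If $\wh\ph$ extends $\ph$ to a group $B\rhd M$ and $\wh\ph^\si=\mu\wh\ph$ with $\mu\in\Lin(B/M)$, then $\mu(b)_{r'}$ is the value of $\delta_\si$ at the automorphism induced by $b$. The matrices $a$ of determinant $1$ generate a finite group together with $\cD(M)$. So $\delta_\si$ is a linear character of $\Aut(M)_\ph$ that is trivial on inner automorphisms, and $\si\mapsto\delta_\si$ is a homomorphism with open kernel. The characters $\mu$ are Galois analogues of those in the proof of \cite[Theorem 2.12]{Sp}. They also occur in \cite{NSV} and \cite{BKNT}.

\begin{defi}\label{sep}
A character $\ph\in\Irr(M)$ is \emph{separated} if
\begin{enumerate}
\item[(S1)] $J_\ph=\prod_r(J_r)_\ph$, and
\item[(S2)] $\delta_\si=1$ for every prime $r$ and every $\si\in(J_r)_\ph$.
\end{enumerate}
\end{defi}

We check (S2) by means of invariant characters that contain $\ph$ once.

\begin{lem}\label{multone}
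Let $\si\in(I_r)_\ph$ and $\alpha\in\Aut(M)_\ph$. Assume that some $\alpha$-invariant generalised character $\Phi$ of $M$ vanishes on the $r$-singular elements and satisfies $\langle\Phi,\ph\rangle=1$. Then $\delta_\si(\alpha)=1$.
\end{lem}
\begin{proof}
We may assume that $\alpha$ is an $\ell$-element for a prime $\ell\neq r$. Now $\Phi$ is an integral combination of the projective indecomposable characters for the prime $r$, with coefficients that are constant on $\alpha$-orbits. So there is an $\alpha$-invariant irreducible $r$-Brauer character $\beta$ whose decomposition number $d_{\ph\beta}$ is prime to $\ell$.

Let $\wh\ph$ extend $\ph$ to $M\rtimes\langle\alpha\rangle$ and write $\wh\ph^\si=\mu\wh\ph$ with $\mu\in\Lin(\langle\alpha\rangle)$. The multiplicities of the extensions of $\beta$ in $\wh\ph$ add up to $d_{\ph\beta}$. The group $\langle\mu\rangle$ permutes these extensions freely. It preserves the multiplicities, as $\wh\ph^\si$ and $\wh\ph$ agree on $r$-regular elements. Thus the order of $\mu$ divides $d_{\ph\beta}$, and $\mu=1$.
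\end{proof}

\begin{lem}\label{products}
Let $\ph\in\Irr(M)$ be faithful. Then $\ph$ is separated in the following cases.
\begin{enumerate}
\item[(a)] $M$ is a non-trivial $p$-group for some prime $p$.
\item[(b)] $M$ is a central product of quasi-simple groups $X_1,\dots,X_k$ that are permuted transitively by $\Aut(M)_\ph$, and the irreducible constituent $\theta$ of $\ph|_{X_1}$ is separated.
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $\QQ_p\subseteq\QQ(\ph)$, so $(J_p)_\ph=1$. For $r\neq p$ and every $r'$-automorphism $\alpha$, the group $J_r$ fixes all characters of the $r'$-group $M\rtimes\langle\alpha\rangle$. This gives (S1) and (S2).

(b) As $\QQ(\ph)=\QQ(\theta)$, (S1) holds. The module affording $\ph$ is a tensor product of simple $X_i$-modules $V_i$. For $\alpha\in\Aut(M)_\ph$ the matrix $a$ can be taken to be a tensor product of isomorphisms between the $V_i$, scaled so that their composite $a_j$ along each cycle $j$ of $\alpha$ has finite order. If $m$ is a product of elements $m_j$, taken from one factor in each cycle, then $\tr(\cD(m)a)=\prod_j\tr(m_ja_j)$. This is non-zero for suitable $m_j$. So $\delta_\si(\alpha)$ is a product of values of the characters $\delta_\si$ of the factors, and (S2) follows.
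\end{proof}

The next statement produces eigenvalues. The use of differences $\psi-\psi^\si$ goes back to Blichfeldt and Burnside, see \cite{Br}. An inclusion--exclusion over eigenvalues, without the congruence, appears in \cite{BN}.

\begin{prop}\label{parity}
Let $(A,N,\chi,g)$ be admissible and assume that $\theta=\chi|_N$ satisfies {\rm(S1)}. Then there is a good pair $(x,\zeta)$ such that $\zeta$ is an eigenvalue of $x$ in a representation affording $\chi$.
\end{prop}
\begin{proof}
Put $y=g_{2'}$ and $E=A/N\langle y\rangle$, a $2$-group. We view the $\si_r$ of \ref{test} as automorphisms of $\QQ_{|A|}$. Let $\cQ$ be generated by the $\si_r$ with $\ell(r)$ odd. Let $\cP$ be generated by the $\si_r$ with $\ell(r)=2$ and by all $\la\in\Lin(A)$ with $\la^2=1$. Then $\cP\times\cQ$ is abelian, $\cP$ is a $2$-group and $|\cQ|$ is odd. We extend the action of $\cP\times\cQ$ on $\Irr(A)$ \emph{linearly} to class functions.

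\smallskip\noindent\emph{Step 1: a character of $\cQ$.}
For $\gamma\in\cQ_\theta$ write $\chi^\gamma=\nu_\gamma\chi$ with $\nu_\gamma\in\Lin(A/N)$. The values of $\nu_\gamma$ lie in $\QQ(\chi)$, since $\chi$ does not vanish on any coset of $N$. Let $r$ be a prime dividing the order of $\nu_\gamma$. If $r$ is odd, then $\QQ_r\subseteq\QQ(\chi)$ and so $\ell(r)\in\{2,r\}$. Hence $\cQ$ acts on roots of unity of $r$-power order through exponents $k\equiv1\pmod r$. For $r=2$ it acts trivially, and we take $k=1$. The exponent $e$ of $\cQ/\cQ_\chi$ is odd and square-free. As $\gamma^e$ fixes $\chi$, the order of $(\nu_\gamma)_r$ divides $1+k+\dots+k^{e-1}$, whose $r$-part is $e_r$. So $\nu_\gamma$ has odd square-free order and is fixed by $\cQ$. It follows that $\gamma\mapsto\nu_\gamma(y)$ is a faithful linear character of $\cQ_\theta/\cQ_\chi$.

We claim that it extends to some $\kappa\in\Lin(\cQ/\cQ_\chi)$ with $\kappa(\si_r)\neq1$ whenever $\ell(r)$ is odd. Consider one Sylow $\ell$-subgroup $V$ of $\cQ/\cQ_\chi$ as an $\FF_\ell$-vector space. It contains the non-zero images $v_r$ of the $\si_r$ with $\ell(r)=\ell$. We are given an injective linear form on the subspace $V_0=V\cap\cQ_\theta/\cQ_\chi$, and we need an extension that vanishes on no $v_r$. By (S1) the $v_r\notin V_0$ with $r\neq\ell$ are independent modulo $V_0$, and we give them the value $1$. Only $v_\ell$ remains, if it occurs and is not in $V_0$. If it is outside the span of $V_0$ and those $v_r$, we give it the value $1$ as well. Otherwise it involves one of those $v_r$, and we change the value of that $v_r$ to $2$ if necessary. This proves the claim. Put
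\[ \varepsilon=\frac1{|\cQ|}\sum_{\gamma\in\cQ}\kappa(\gamma)^{-1}\gamma. \]

\smallskip\noindent\emph{Step 2: a sum that is a unit above $2$.}
For a class function $f$ and $a\in A$ let
\[ [f]_a=\frac1{|N|}\sum_{x\in Na}f(x)\overline{\chi(x)}. \]
Then $[\xi\chi]_a=\xi(a)$ for $\xi\in\Irr(A/N)$, and $[\psi]_a=0$ if $\psi\in\Irr(A)$ does not lie over $\theta$. Let $\cX$ be a subset of the orbit $\cP\chi$ in which every restriction to $N\langle y\rangle$ of a member of $\cP\chi$ occurs exactly once. Two members have the same restriction if and only if they differ by a factor from $\Lin(E)$.

The $2$-group $\cP_\theta$ fixes one of the extensions of $\theta$ to $N\langle y\rangle$, say $\chi_0$, as their number is odd. Write $\chi|_{N\langle y\rangle}=\nu\chi_0$ with $\nu$ trivial on $N$, and let $\omega=\nu(y)$. Let $\Omega$ be the set of conjugates of $\omega$ under the Galois components of the elements of $\cP_\theta$. The orders of the elements of $\omega^{-1}\Omega$ involve only primes $r$ with $\ell(r)=2$, so these elements are fixed by $\cQ$. Since $(\cP\times\cQ)_\theta=\cP_\theta\times\cQ_\theta$, we get
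\begin{equation}\label{unit}
\sum_{\psi\in\cX}[\varepsilon\psi]_y=\frac{|\cQ_\theta|}{|\cQ|}\,\omega^{-1}\sum_{\omega'\in\Omega}\omega'.
\end{equation}
For each $r$ the conjugates of $\omega_r$ under the torsion subgroup of $I_r$ are part of a $\ZZ$-basis of $\ZZ[\omega_r]$. This is clear if $\omega_r^r=1$, and otherwise they are part of a basis over $\ZZ[\omega_r^r]$. Therefore $\Omega$ is part of a $\ZZ$-basis of $\ZZ[\omega]$, and its sum is not divisible by $2$. As $2$ is unramified in $\ZZ[\omega]$, some maximal ideal above $2$ of the ring of all algebraic integers does not contain this sum. Let $\cO$ be the localisation at that ideal and $\fm$ its maximal ideal. Then \eqref{unit} is a unit of $\cO$.

\smallskip\noindent\emph{Step 3: sums that lie in $\fm$.}
Let $W=\{a\in A\mid a_{2'}\in Ny\}$. For $a\in W$ and $\xi\in\Irr(A/N)$ we have $\xi(a)\equiv\xi(y)\pmod\fm$. Let $\Xi$ be an $\cO$-linear endomorphism of $\cO\Irr(A)$ that commutes with multiplication by $\Lin(E)$. Then
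\[ \Sigma(\Xi)=\sum_{\psi\in\cX}[\Xi\varepsilon\psi]_a+\fm\ \in\cO/\fm \]
does not depend on $a\in W$, and $\Sigma(1)\neq0$ by Step 2. We claim:
\begin{enumerate}
\item[$(*)$] Let $a\in W$ and let $\tau\in\cP$ move $\chi|_{N\langle a\rangle}$. If the function $b(\psi)=[\Xi\varepsilon\psi]_a$ on $\cP\chi$ is $\tau$-invariant, then $\Sigma(\Xi)=0$.
\end{enumerate}
Indeed $b(\mu\psi)=\mu(a)b(\psi)$ for $\mu\in\Lin(E)$, so $b(\psi)$ modulo $\fm$ depends only on $\psi|_{N\langle y\rangle}$. If $\tau$ moves $\chi|_{N\langle y\rangle}$, it moves all these restrictions because $\cP$ is abelian. Its orbits on them have even length, and $\Sigma(\Xi)=0$. Otherwise each $\psi\in\cP\chi$ satisfies $\tau\psi=\mu\psi$ for some $\mu\in\Lin(E)$. Here $\mu(a)\neq1$, since $\tau$ moves $\psi|_{N\langle a\rangle}$. Hence $b=0$, and $(*)$ is proved.

\smallskip\noindent\emph{Step 4: inclusion--exclusion.}
Let $\pi_0$ be the set of odd $r\in\pi$ with $\ell(r)=2$. For $I\subseteq\pi_0$ and a character $\psi$, let $(T_I\psi)(x)$ be the sum, with multiplicities, of those eigenvalues of $x$ in a representation affording $\psi$ that are fixed by $\si_r$ for all $r\in I$. We extend $T_I$ linearly. Let $\Lambda_0=\{\la\in\Lin(A)\mid\la^2=1,\ \la\chi\neq\chi\}$. For $\Lambda\subseteq\Lambda_0$ let $e_\Lambda$ be the characteristic function of the set of $x\in A$ with $\Cent_A(x_{2'})\leq\ker\la$ for all $\la\in\Lambda$.

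The operator $\Xi=e_\Lambda T_I$ commutes with multiplication by linear characters of $2$-power order. It also preserves $\cO\Irr(A)$. To see this, let $H_1\times H_2$ be a nilpotent subgroup, where $H_1$ is a $2$-group and $|H_2|$ is odd. On it $e_\Lambda$ depends only on the second coordinate, and $T_I(\psi_1\times\psi_2)=\psi_1\times T_I\psi_2$. Every $\cO$-valued class function on $H_2$ lies in $\cO\Irr(H_2)$, so Brauer's characterisation of characters applies.

If $(\Lambda,I)\neq(\emptyset,\emptyset)$, let $\tau$ be an element of $\Lambda$ or some $\si_r$ with $r\in I$. Then $\Xi\tau=\Xi$, where for $\tau\in\Lambda$ we use $x\in\Cent_A(x_{2'})$. Moreover $\tau$ moves $\chi$. As $W$ maps onto $E$, it moves $\chi|_{N\langle a\rangle}$ for some $a\in W$. So $\Sigma(\Xi)=0$ by $(*)$. Consequently
\[ \Pi=\sum_{\Lambda\subseteq\Lambda_0,\ I\subseteq\pi_0}(-1)^{|\Lambda|+|I|}e_\Lambda T_I \]
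satisfies $\Sigma(\Pi)=\Sigma(1)\neq0$. Thus $\psi\mapsto[\Pi\varepsilon\psi]_g$ is a non-zero function on $\cP\chi$. If $2\in\pi$ it is not $\si_2$-invariant, again by $(*)$. So there are $\psi\in\cP\chi$ and $x\in Ng$ with $(\Pi\varepsilon v)(x)\neq0$, where $v=\psi-\psi^{\si_2}$ if $2\in\pi$ and $v=\psi$ otherwise.

The factor $\sum_\Lambda(-1)^{|\Lambda|}e_\Lambda(x)$ is non-zero, which means that $x$ satisfies (G2). Further
\[ (\Pi\varepsilon v)(x)=\sum_\zeta\frac1{|\cQ|}\sum_{\gamma\in\cQ}\kappa(\gamma)^{-1}(\zeta^\gamma-\zeta^{\si_2\gamma}), \]
where the term $\zeta^{\si_2\gamma}$ is omitted if $2\notin\pi$, and $\zeta$ runs over the eigenvalues of $x$ for $\psi$ that are moved by all $\si_r$ with $r\in\pi_0$. An eigenvalue fixed by one of the remaining $\si_r$ contributes $0$. Hence some $\zeta$ is moved by all $\si_r$. Up to sign it is a Galois conjugate of an eigenvalue of $x$ for $\chi$, and that eigenvalue satisfies (G1) and (G3).
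\end{proof}

\begin{proof}[Proof of Theorem \ref{eigen}]
Apply the preceding proof to $(A,A,\chi,1)$. Condition (S1) was used only to find $\kappa$. Now $\cQ/\cQ_\chi$ is cyclic, so any faithful $\kappa$ will do. We obtain an element with an eigenvalue of order divisible by $c(\chi)$, and take a suitable power.
\end{proof}

We next pass to quotients and subgroups.

\begin{defi}
A \emph{reduction} of an admissible quadruple $(A,N,\chi,g)$ consists of a proper subgroup $H$ with $A=NH$ and some $\eta\in\Irr(H)$ that is irreducible on $N\cap H$, such that
\begin{enumerate}
\item[(R1)] $\QQ(\chi|_B)\subseteq\QQ(\eta|_{B\cap H})$ whenever $N\leq B\leq A$,
\item[(R2)] $\la\chi=\chi$ for every $\la\in\Lin(A)$ with $\la|_H\,\eta=\eta$, and
\item[(R3)] the $\cS(\chi)$-orbit of $\eta$ has length at most $\chi(1)/\eta(1)$.
\end{enumerate}
\end{defi}

\begin{lem}\label{reduce}
Let $(A,N,\chi,g)$ be admissible.
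\begin{enumerate}
\item[(a)] If $(H,\eta)$ is a reduction and $g\in H$, every good pair for $(H,N\cap H,\eta,g)$ is good for $(A,N,\chi,g)$.
\item[(b)] If $K\lhd A$, $K\leq N$ and $\chi|_K$ is not homogeneous, then there is a reduction.
\item[(c)] Let $K=\ker\chi$. If $(A/K,NK/K,\chi,gK)$ has a good pair, so has $(A,N,\chi,g)$.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), conditions (G1), (G2) and (G3) follow from (R1), (R2) and (R3), respectively.

For (b) let $H$ be the inertia group of a constituent $\vartheta$ of $\chi|_K$ and $\eta$ the Clifford correspondent of $\chi$. Since $\chi|_N$ is irreducible, $A=NH$. So $\chi|_B$ is induced from $\eta|_{B\cap H}$ for $N\leq B\leq A$. This gives (R1), (R2) and the irreducibility on $N\cap H$. The group $\cS(\chi)$ permutes the $|A:H|$ constituents of $\chi|_K$, and the stabiliser of $\vartheta$ fixes $\eta$. This gives (R3).

For (c) let $(\bar x,\zeta)$ be good for the quotient. Let $\bar Q$ be a Sylow $2$-subgroup of $\Cent_{A/K}(\bar x_{2'})$ containing $\bar x_2$. Let $B\leq A$ be the preimage of $\langle\bar x_{2'}\rangle\times\bar Q$ and $Q$ a Sylow $2$-subgroup of $B$. The group $B/(K\cap N)$ embeds in $B/K\times A/N$, so it is nilpotent and $B=(K\cap N)\NNN_B(Q)$. Hence $\bar x$ has a preimage $x\in Ng$ that normalises $Q$. Conditions (G1) and (G3) hold for $(x,\zeta)$, since $K\leq\ker\la$ for $(\la,\si)\in\cS(\chi)$. Let $\la$ be as in (G2). It is trivial on $Q=\Cent_Q(x_{2'})[Q,x_{2'}]$ and hence on $B$. So it is a character of $A/K$ that is trivial on $\bar Q$, hence on $\Cent_{A/K}(\bar x_{2'})$. Thus $\la\chi=\chi$.
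\end{proof}

We can now state the criterion.

\begin{theorem}\label{criterion}
Assume that some admissible quadruple has no good pair. Then there is an admissible quadruple $(A,N,\chi,g)$ such that
\begin{enumerate}
\item[(i)] $\chi$ is faithful and the quadruple has no reduction,
\item[(ii)] $N$ contains a normal subgroup $M$ of $A$ that is a central product of $A$-conjugate quasi-simple groups $X_1,\dots,X_k$, and $\chi|_M$ is a multiple of some $\ph\in\Irr(M)$, and
\item[(iii)] the irreducible constituent $\theta$ of $\ph|_{X_1}$ is not separated.
\end{enumerate}
\end{theorem}
\begin{proof}
Choose a quadruple without a good pair such that $(\chi(1),|N|)$ is lexicographically minimal. By Lemma \ref{reduce} we may assume (i), and $\chi$ is homogeneous on every normal subgroup of $A$ inside $N$. This has the following consequence.
\begin{enumerate}
\item[$(\dagger)$] Let $K\lhd A$ with $K\leq N$, and $\la\in\Lin(A)$ with $\la^2=1$. If $\la|_K$ fixes the irreducible constituent of $\chi|_K$, then $\la|_K=1$.
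\end{enumerate}
Otherwise that constituent would split into two distinct characters on $K\cap\ker\la$.

If $\chi(1)=1$, then $A$ is cyclic and $(x,\chi(x))$ is good for a generator $x\in Ng$ of $N\langle g\rangle$. So $N$ is not abelian. Its abelian characteristic subgroups are central. Considering the generalised Fitting subgroup, we find $M\lhd A$ inside $N$ that is a non-abelian group of prime power order or is the product of an $A$-orbit of components. Let $\ph$ be the irreducible constituent of $\chi|_M$, so that $\ph(1)>1$. By Lemma \ref{products} it suffices to show that $\ph$ is not separated. Assume that it is. Then $M<N$ by Proposition \ref{parity}. We fix $\si_r$ ($r\in\pi$) as in \ref{test} and construct a good pair.

\smallskip\noindent\emph{Step 1: a normalised extension.}
There is a finite central extension $\wh A\to A$, containing a normal copy of $M$ above $M$, such that $\ph$ extends to some $\wh\ph\in\Irr(\wh A)$, see the proof of \cite[11.28]{Isa}. Let $\pi_1$ be the set of $r\in\pi$ such that $\si_r$ fixes $\ph$. For these $r$ write $\wh\ph^{\si_r}=\mu_r\wh\ph$ with $\mu_r\in\Lin(\wh A/M)$.

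On the roots of unity of $r$-power order, $z\mapsto z^{\si_r}z^{-1}$ is surjective with finite kernel. Consider the tuples $(a,(z_r)_{r\in\pi_1})$, where $a\in\wh A$ and $z_r$ is such a root with $z_r^{\si_r}z_r^{-1}=\mu_r(a)_r$. They form another finite central extension of $A$, and $\wh\ph(a)\prod_rz_r^{-1}$ is a character of it extending $\ph$. After passing to this extension, each $\mu_r$ has order prime to $r$. By \ref{delta} and (S2), either $\mu_r=1$, or $r$ is odd and $\mu_r$ has $2$-power order.

\smallskip\noindent\emph{Step 2: two smaller quadruples.}
Write $\chi=\wh\ph\rho$ with $\rho\in\Irr(\wh A/M)$. Let $\wh N$ be the preimage of $N$ and $\wh g$ a preimage of $g$. Since $\rho(1)<\chi(1)$, the admissible quadruple $(\wh A/M,\wh N/M,\rho,\wh gM)$ has a good pair $(wM,b)$. Let $Q/M$ be a Sylow $2$-subgroup of the centraliser of $w_{2'}M$ that contains $w_2M$. Then:
\begin{enumerate}
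\item[$(\ddagger)$] A linear character of $\wh A/M$ of $2$-power order that is trivial on $Q$ is trivial.
\end{enumerate}
It suffices to check this for a character $\la$ with $\la^2=1$. Then $\la\rho=\rho$ by (G2). So $\la$ is trivial on the central kernel of $\wh A\to A$ and $\la\chi=\chi$. By $(\dagger)$ we get $\la|_N=1$, whence $\la=1$.

Inside $\wh A\times\langle b\rangle$ put $w_1=(w,b)$ and $A_1=(Q\times\langle b_2\rangle)\langle w_1\rangle$. Define $\ph_1\in\Irr(A_1)$ by $\ph_1(a,z)=z\wh\ph(a)$. The quadruple $(A_1,M,\ph_1,w_1)$ is admissible. It has a good pair $(x_1,\zeta)$, because $\ph(1)\leq\chi(1)$ and $|M|<|N|$. Here $x_1=(\wh x,b)$ with $\wh x\in Mw$. Let $x\in Ng$ be the image of $\wh x$.

\smallskip\noindent\emph{Step 3: the pair $(x,\zeta)$ is good.}
For (G1) it suffices by \ref{test} to show that each $\si_r$ moves $\ph_1^{(r)}$. This is clear for $r\notin\pi_1$. For $r\in\pi_1$, the automorphism $\si_r$ multiplies $\ph_1$ by the linear character $(a,z)\mapsto\mu_r(a)z^{\si_r}z^{-1}$. If $\mu_r\neq1$, then $r$ is odd and this character is non-trivial on $Q$ by $(\ddagger)$. If $\mu_r=1$, then $\si_r$ moves $\rho^{(r)}$ and hence $b$, so the character is non-trivial at $w_1$.

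Let $\la$ be as in (G2). Its inflation to $A_1$ is trivial on $\Cent_{A_1}((x_1)_{2'})$, so it fixes $\ph_1$. By $(\dagger)$ it is trivial on $M$, and therefore on $A_1$. Now $(\ddagger)$ gives $\la=1$.

Finally let $(\la,\si)\in\cS(\chi)$. Then $\la\wh\ph^\si$ extends $\ph$. It follows that $\la=\la'\la''$ with $(\la',\si)\in\cS(\wh\ph)$, $\la''\in\Lin(\wh A/M)$ and $(\la'',\si)\in\cS(\rho)$. For $\la_1(a,z)=\la'(a)z(z^\si)^{-1}$ we have $(\la_1,\si)\in\cS(\ph_1)$ and
\[ \la(x)\zeta^\si=\big(\la_1(x_1)\zeta^\si\big)\cdot\big(\la''(w)b^\si\big)\cdot b^{-1}. \]
Hence $d(\chi,x,\zeta)\leq d(\ph_1,x_1,\zeta)\,d(\rho,wM,b)\leq\ph(1)\rho(1)=\chi(1)$. So $(x,\zeta)$ is good, a contradiction.
\end{proof}

\section{Results for quasi-simple groups}\label{sec3}
In this section we rule out the situation of Theorem \ref{criterion}.

\begin{notation}\label{lie}
Let $\bG$ be a simply connected simple algebraic group over $\FF=\overline\FF_p$, and $F$ a Steinberg endomorphism such that $G=\bG^F$ is quasi-simple. Let $\cA$ be the centraliser of $F$ in the group generated by the bijective endomorphisms of $\bG$. By \cite[1.15.7, 2.5.4]{GLS} we have $\cA/\langle F\rangle=\Aut(G)$, and there is a homomorphism $\deg\colon\cA\to\ZZ$ with $\deg F>0$. Its kernel $\cA_0$ consists of the algebraic automorphisms in $\cA$, and the elements of positive degree are Steinberg endomorphisms. Automorphisms of central quotients of $G$ lift uniquely to $G$. For dual groups and the rational series $\cE(G,s)$ we refer to \cite{CE}.
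\end{notation}

\begin{lem}\label{nonlie}
Let $X$ be a quasi-simple group that is not a quotient of any group $G$ as above. Then every faithful $\theta\in\Irr(X)$ is separated.
\end{lem}
\begin{proof}
The group $S=X/\Z(X)$ is alternating, sporadic, the Tits group, or one of the groups of Lie type with an exceptional multiplier. Among them $\Out(S)$ is a $2$-group unless $S$ is $\mathsf A_2(4)$, ${}^2\mathsf A_5(2)$, $\mathsf D_4(2)$, ${}^2\mathsf B_2(8)$ or ${}^2\mathsf E_6(2)$. In these five cases $\Z(X)$ is cyclic of even order, while the outer automorphisms of order $3$ act without fixed points on the $2$-part of the multiplier \cite[6.3.1]{GLS}. So $\Out(X)$ is always a $2$-group. As $\delta_\si$ has odd order for $\si\in J_r$, (S2) holds.

Let $S=\mathfrak A_n$ with $n\geq8$. A Galois orbit of conjugacy classes has length at most $2$ in $S$, hence length $1$, $2$ or $4$ in $X$. So $J$ fixes $\theta$.

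In the other cases, assume that (S1) fails. Then for some odd prime $\ell$ there are distinct primes $r_1,r_2$ and $\ell$-elements $\tau_i\in J_{r_i}$ that move $\theta$. The generalised character $\theta-\theta^{\tau_1}-\theta^{\tau_2}+\theta^{\tau_1\tau_2}$ is non-zero and is supported on elements of order divisible by $r_1r_2$. Since $\Z(X)$ is a $\{2,3\}$-group, $S$ has an element of order $r_1r_2$. But $r_1\equiv r_2\equiv1\pmod\ell$, so $r_1r_2=91$ or $r_1r_2\geq133$. By \cite{Atlas}, none of these groups has an element of order $91$ or of order larger than $119$.
\end{proof}

\subsection{Lusztig induction}\label{lusztig}
The following facts hold for every connected reductive group $\bG$ with a Steinberg endomorphism $F$. Let $\bP=\bL\bU$ be a parabolic subgroup with $F$-stable Levi complement $\bL$, and
\[ \bY_\bP=\{x\bU\in\bG/\bU\mid x^{-1}F(x)\in\bU F(\bU)\}. \]
Let $V$ afford $\psi\in\cE(\bL^F,s)$, where $\Cent^\circ_{\bG^*}(s)\leq\bL^*$. Then $H^i_c(\bY_\bP)\otimes_{\bL^F}V$ is zero for $i\neq\dim\bY_\bP$, and for $i=\dim\bY_\bP$ its isomorphism type does not depend on $\bP$. See \cite[\S11]{BR}, combined with a regular embedding, and \cite[Theorems 1.3, 7.2]{BDR}. We denote its character by $\R_\bL^\bG(\psi)$. This is Lusztig induction up to sign, and the degree is $|\bG^F:\bL^F|_{p'}\,\psi(1)$. If $\Cent_{\bG^*}(s)\leq\bL^*$, then $\R_\bL^\bG$ is a bijection $\cE(\bL^F,s)\to\cE(\bG^F,s)$, by a theorem of Lusztig.

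\begin{defi}
In the setting of \ref{lie}, a character $\theta\in\Irr(G)$ \emph{descends} if there are a proper Levi subgroup $\bL$ and a character $\psi$ as in \ref{lusztig} such that
\begin{enumerate}
\item[(L1)] $\theta=\R_\bL^\bG(\psi)$,
\item[(L2)] the $G$-class of $(\bL,\psi)$ is stable under $\cA_\theta$,
\item[(L3)] the stabiliser of $(\bL,\psi)$ in $\cA_0$ stabilises a parabolic subgroup $\bP$ with Levi complement $\bL$, and
\item[(L4)] the $\cG_\theta$-orbit of $\psi$ has length at most $\theta(1)/\psi(1)$.
\end{enumerate}
\end{defi}

Field automorphisms need not act on $\bY_\bP$. As in \cite{Di} and \cite{Ru}, we make them algebraic by restriction of scalars.

\begin{prop}\label{descent}
Let $(A,N,\chi,g)$ be admissible and let $M$, $X_i$ and $\ph$ be as in Theorem {\rm\ref{criterion}(ii)}. Assume that $X_1$ is a quotient of $G$ and that the constituent $\theta$ of $\ph|_{X_1}$, viewed as a character of $G$, descends. Then the quadruple has a reduction.
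\end{prop}
\begin{proof}
By (L2), conjugation in $A$ transports the class of $(\bL,\psi)$ to a well-defined class of pairs for each $X_i$. The group $A$ acts on the product of these $k$ classes, and $M$ is transitive on it. Let $H$ be the stabiliser of a point with first coordinate $(\bL,\psi)$. Then $A=MH$. By (L3) the stabiliser of $(\bL,\psi)$ in $G$ lies in $\NNN_\bP(\bL)=\bL$. So $L=M\cap H$ is the image of $(\bL^F)^k$, and $H<A$.

\smallskip\noindent\emph{Step 1: an algebraic group on which $H$ acts.}
Let $H_1=\NNN_H(X_1)$. Let $\w H$ be the group of pairs $(b,\beta)\in H_1\times\cA$ such that $b$ and $\beta$ induce the same automorphism of $G$. The pairs with $\deg\beta=0$ project isomorphically onto a normal subgroup $H_0$ of $H_1$. Thus $H_0$ acts algebraically on $\bG$, stabilising $\bL$ and $\bP$. Choose $(a_1,F_1)\in\w H$ of minimal positive degree, so that $\w H=H_0\rtimes\langle(a_1,F_1)\rangle$. Define
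\[ \bM=\{f\colon H\to\bG\mid f(ba)=b(f(a))\text{ for }b\in H_0,\ a\in H\}, \]
\[ (F'f)(a)=F_1(f(a_1^{-1}a)),\qquad (h\cdot f)(a)=f(ah)\quad(h\in H). \]
Then $\bM$ is a direct product of $km$ copies of $\bG$, where $m=|H_1:H_0|$. The endomorphism $F'$ permutes the factors in $k$ cycles of length $m$, and $F'^m$ acts as $F$ on each factor. The group $H$ acts by algebraic automorphisms that commute with $F'$. It stabilises the subgroups $\bL'$ and $\bP'$ of functions with values in $\bL$ and $\bP$, and $\bL'$ is $F'$-stable.

The group $\bM^{F'}\cong G^k$ consists of the $H_1$-equivariant functions $H\to G$. Let $a$ run over representatives of the cosets $H_1a$, and let a bar denote the map $G\to X_1$. Then $f\mapsto\prod_aa^{-1}\overline{f(a)}a$ is an $H$-equivariant surjection $\bM^{F'}\to M$ with central kernel $Z_0$. It maps $\bL'^{F'}$ onto $L$, and $\ph$ inflates to $f\mapsto\prod_a\theta(f(a))$. An element of $L\leq H$ acts on $\bM$ as conjugation by its preimages. Let $\psi'$ be the $H$-invariant character $f\mapsto\prod_a\psi(f(a))$ of $\bL'^{F'}$.

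For the moment choose one factor in each cycle, and use in that cycle the parabolic subgroup $\bP\times F'(\bP)\times\dots\times F'^{m-1}(\bP)$. Projection to the chosen factors identifies the corresponding variety with $\bY_\bP^k$. The same holds for tori, so Lusztig series correspond and $\psi'$ satisfies the hypothesis of \ref{lusztig}. By the K\"unneth formula $\R_{\bL'}^{\bM}(\psi')=\ph$, and by \ref{lusztig} we may compute this with $\bP'$ instead. In particular $\psi'$ is trivial on $Z_0$, and we view it as a character of $L$.

\smallskip\noindent\emph{Step 2: the character $\eta$.}
The group $(\bM^{F'}\times\bL'^{F'})\rtimes H$ acts on $\bY_{\bP'}$, where $(u,l)$ acts by $x\mapsto uxl^{-1}$. On the $Z_0$-fixed part of the cohomology this gives an action of $(M\times L)\rtimes H$. It factors through the surjection $(u,l,h)\mapsto(uh,lh)$ onto
\[ D=\{(a,h)\in A\times H\mid aM=hM\}, \]
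because the elements $(l,l,l^{-1})$ act trivially. Let $\Theta$ be the resulting Lefschetz character of $D$, multiplied by $(-1)^{\dim\bY_{\bP'}}$. It has rational values by \cite[3.3]{DL}. The $\overline{\psi'}$-isotypic part for $1\times L$ lies in the single degree $\dim\bY_{\bP'}$. It is a $D$-module $W$ that affords $\ph\times\overline{\psi'}$ on $M\times L$.

If an $H$-module $V'$ affords $\eta\in\Irr(H\mid\psi')$, then $(W\otimes V')^{1\times L}$ is an $A$-module of dimension $\ph(1)\eta(1)/\psi'(1)$. Its character is
\begin{equation}\label{transfer}
\R(\eta)(a)=\frac1{|L|}\sum_{h\in H\cap aM}\Theta(a,h)\eta(h).
\end{equation}
Let $V$ afford $\chi$. The $H$-module $\Hom_M(W,V)$ has dimension $\psi'(1)\chi(1)/\ph(1)$. By adjunction it contains $\eta$ if and only if $\R(\eta)$ contains $\chi$. Comparing dimensions, we see that it is simple, and that its character is the unique $\eta\in\Irr(H\mid\psi')$ with $\R(\eta)=\chi$.

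The construction commutes with restriction to subgroups between $M$ and $A$, so $\eta|_{N\cap H}$ is irreducible. Formula \eqref{transfer} gives (R1). Since $M$ is perfect, it also shows that $\R$ commutes with every $(\la,\si)\in\Lin(A)\rtimes\cG_\psi$. This gives (R2). Finally, $(\la,\si)\in\cS(\chi)$ implies $\si\in\cG_\theta$, and by uniqueness the pair fixes $\eta$ if $\si\in\cG_\psi$. As $\chi(1)/\eta(1)=(\theta(1)/\psi(1))^k$, condition (R3) follows from (L4).
\end{proof}

It remains to show that every character of $G$ descends or is separated. We begin with the defining prime. The rationality of unipotent classes used here was studied by Tiep and Zalesskii \cite{TZ2}.

\begin{lem}\label{defining}
Every $\si\in J_p$ fixes every $\theta\in\Irr(G)$, and $\delta_\si=1$.
\end{lem}
\begin{proof}
We may assume $p\geq7$. It suffices to show that $\si$ fixes the characters of $G\rtimes\langle\alpha\rangle$ for every $p'$-automorphism $\alpha$. For an element $x$ of this group put $t=x_{p'}$ and $u=x_p\in\Cent_G(t)$. Since $\si$ has odd order, it sends the class of $x$ to that of $tu^k$, where $k$ is a non-zero square modulo $p$. We show that $u$ and $u^k$ are conjugate in $\Cent_G(t)$.

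Let $\beta\in\cA$ induce the same automorphism as $t$. Then $\langle\beta,F\rangle=B_0\times\langle F'\rangle$, where $B_0\leq\cA_0$ is a cyclic $p'$-group and $F'$ is a Frobenius endomorphism. So $\Cent_G(t)=\bC^{F'}$ for $\bC=\bG^{B_0}$, which is connected reductive by \cite[8.1]{St}. We may replace $\bC$ by the simply connected cover of its derived group.

As $p$ is good, there is an $F'$-stable cocharacter $\la$ associated with $u$. Let $\bU_i$ be generated by the root subgroups of $\la$-weight at least $i$. Then $u\in\bU_2$, the $\bU_1$-class of $u$ is $u\bU_3$, and $\Cent_{\bU_1}(u)$ is connected. (See \cite[Theorem 26]{Mc} and \cite[Theorem 2.3]{Pr}, transported by a Springer isomorphism.) Choose $c\in\FF_p$ with $c^2k=1$. The $F'$-fixed element $\la(c)$ acts on $\bU_2/\bU_3$ as the scalar $c^2$, so it conjugates $u^k$ into $u\bU_3$. By Lang's theorem the result is $\bU_1^{F'}$-conjugate to $u$.
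\end{proof}

\begin{prop}\label{notA}
Assume that $\bG$ is not of type $\mathsf A$. Then every $\theta\in\Irr(G)$ descends or is separated.
\end{prop}
\begin{proof}
Let $\theta\in\cE(G,s)$. A prime $r\geq7$ with $r\neq p$ is good and does not divide $|\Z(\bG)|$. So centralisers of $r$-elements in $\bG$ and $\bG^*$ are connected, and are Levi subgroups \cite[13.16]{CE}.

\smallskip\noindent\emph{Case 1: $s$ is a $\{2,3,5\}$-element.}
Let $r\geq7$, $r\neq p$. By \cite[Theorem 5.1]{GH} and \cite[Theorem A]{Ge}, the characters in the series of $r'$-elements restrict to a $\ZZ$-basis of the generalised $r$-Brauer characters of $G$. The argument there also covers the Suzuki and Ree groups, so we recall it. The restrictions generate, because every irreducible character is Lusztig induced from the product of such a character of a Levi subgroup with a linear character of $r$-power order. Their number is the number of $r$-regular classes: one sorts characters and classes by their $r$-parts and uses induction over Levi subgroups. The numbers of classes of $r$-elements with centralisers $\bL$ and $\bL^*$ agree, by M\"obius inversion from $|\Z^\circ(\bL)^F|=|\Z^\circ(\bL^*)^F|$.

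For $\si\in J_r$ the characters $\theta$ and $\theta^\si$ lie in $\cE(G,s)$ and agree on $r$-regular elements, so they are equal. The member $\Phi$ of the dual basis that corresponds to $\theta$ is a generalised projective character with $\langle\Phi,\theta\rangle=1$. It is $\Aut(G)_\theta$-invariant, as the basis is $\Aut(G)$-stable. Lemma \ref{multone} gives $\delta_\si=1$. Together with Lemma \ref{defining} this shows that $\theta$ is separated.

\smallskip\noindent\emph{Case 2: $s$ has order $er$ for a prime $r\geq7$.}
Put $t=s^e$ and $\bL^*=\Cent_{\bG^*}(t)$. Let $\psi\in\cE(\bL^F,s)$ satisfy (L1). Consider all pairs $(\bL_1,\psi_1)$ with $\psi_1\in\cE(\bL_1^F,s_1)$, $\bL_1^*=\Cent_{\bG^*}(s_1^e)$ and $\R_{\bL_1}^\bG(\psi_1)=\theta$. As $s_1$ is conjugate to $s$, they form one $G$-class by the bijection in \ref{lusztig}. If $\psi_1$ occurs in the Deligne--Lusztig character of $(\bT,\vartheta)$, the condition on $\bL_1$ says that its coroots are exactly those orthogonal to $\vartheta^e$. This is preserved by $\cA$, and (L2) follows.

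Let $B$ be the stabiliser of $(\bL,\psi)$ in $\cA_0$. It fixes the linear character $\wh t$ of $\bL^F$ dual to $t$, because $\wh t$ extends each of the characters $\vartheta^e$ belonging to $\psi$. So $B$ acts on the character lattice $X(\bL)$ and fixes $t\in\Z(\bL^*)=X(\bL)\otimes\FF^\times$. The stabiliser of $t$ in the Weyl group is the Weyl group of $\bL$. Hence the elements of $B$ that are inner on $\bG$ act trivially on $X(\bL)$, and $B$ acts through a group of order dividing $6$. Taking the norm of $t$ under this group shows that $t\in X(\bL)^B\otimes\FF^\times$. Thus no coroot outside $\bL$ vanishes on $X(\bL)^B$. Choose $\omega\in X(\bL)^B$ on which none of them vanishes. The roots $\alpha$ with $\langle\omega,\alpha^\vee\rangle\geq0$ define a parabolic subgroup as in (L3).

Let $\si\in\cG_\theta$ raise the $|G|$-th roots of unity to the power $k$. Then $s^k$ is conjugate to $s$. If $k\equiv1\pmod r$, the conjugating element centralises $t$, so $\psi^\si=\psi$. The orbit in (L4) is therefore not longer than the $\cG_\theta$-orbit of a primitive $r$-th root of unity. For any $\si\in\cG_\theta$ the element $t^k$ is conjugate to $t$. So $\cG_\theta$ fixes the non-trivial irreducible character $\R_\bL^\bG(\wh t\,)$, which has degree $\theta(1)/\psi(1)$. An element of order $r$ of $G$ is not central. In a representation affording this character it thus has an eigenvalue of order $r$, and all its $\cG_\theta$-conjugates are eigenvalues. This proves (L4).
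\end{proof}

In type $\mathsf A$ the diagonal automorphisms can have arbitrary order, and we need the splitting of stabilisers from \cite{Sp}, in the form given in \cite{CS}.

\begin{prop}\label{typeA}
Assume $\bG=\SL_n(\FF)$. Then every $\theta\in\Irr(G)$ descends or is separated.
\end{prop}
\begin{proof}
The action of $\cA$ extends to $\w\bG=\GL_n(\FF)$. Let $\w G=\w\bG^F=\GL_n(\epsilon q)$, where $\epsilon=-1$ in the unitary case. Let $Z\leq\FF^\times$ be the group of scalars in $\w G$. Duality gives an isomorphism $z\mapsto\wh z$ from $Z$ onto $\Lin(\w G/G)$. Choose $\w\theta\in\cE(\w G,s)$ over $\the\numexpr0\relax\theta$, and let $d$ be the order of the group $Z_1=\{z\in Z\mid\wh z\w\theta=\w\theta\}$. Then $\w\theta|_G$ is a sum of $d$ distinct irreducible characters. Each $\si\in\cG$ is given by an exponent $k\in\wh\ZZ^\times$, which we also let act on $\FF^\times$.

\smallskip\noindent\emph{Case 1: an odd prime $r$ divides the order of $s^d$ modulo scalars.}
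Choose a multiple $e$ of $d\,|\w G|_{r'}$ such that the $r$-element $t=s^e$ has order $r$ modulo scalars. Let $\w\bL$ be dual to the centraliser of $t$, put $\bL=\w\bL\cap\bG$, and write $\w\theta=\R_{\w\bL}^{\w\bG}(\w\psi)$ with $\w\psi\in\cE(\w\bL^F,s)$. As before, $\w\psi$ is the only character with this image that lies in a series $\cE(\w\bL^F,s_1)$ with $s_1^e=t$. Hence its stabiliser in $Z$ is $Z_1$, and $\w\psi|_{\bL^F}$ has $d$ irreducible constituents. Their images under $\R_\bL^\bG$ are non-zero characters with sum $\w\theta|_G$. So exactly one constituent $\psi$ satisfies (L1).

If $\beta\in\cA_\theta$, then $\w\theta^\beta=\wh z\w\theta$ for some $z\in Z$. As in Proposition \ref{notA}, the pair $(\w\bL^\beta,\wh z^{-1}\w\psi^\beta)$ is conjugate to $(\w\bL,\w\psi)$ under $\w G=\w\bL^FG$, hence under $G$. The uniqueness of $\psi$ now gives (L2).

The general linear factors of $\w\bL$ correspond to the distinct eigenvalues $a$ of $t$, and their determinants $\det_a$ form a basis of $X(\w\bL)$. Let $\beta\in\cA_0$ stabilise $(\bL,\psi)$. It multiplies $\w\psi$ by some $\wh z$, and hence $t$ by $z^e$. If $\beta$ is inner on $\bG$, it is induced by $\w G$. Then $z\in Z_1$, so $z^e=1$ and $\beta$ fixes every $\det_a$. Therefore all other $\beta$ act in the same way, by $\det_a\mapsto-\det_{\iota(a)}$ for an involution of the form $\iota(a)=ca^{-1}$. The eigenvalues have odd order, so $\iota$ has at most one fixed point. Thus the stabiliser fixes some $\omega=\sum_an_a\det_a$ with pairwise distinct $n_a$. This defines a parabolic subgroup as in (L3).

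For $\si\in\cG_\theta$ choose $z\in Z$ with $\wh z\w\theta^\si=\w\theta$. Then $z^e$ is well defined, and the maps $a\mapsto a^kz^e$ give an action of $\cG_\theta$ on the eigenvalues of $t$. If $\si$ acts trivially, uniqueness gives $\wh z\w\psi^\si=\w\psi$ and then $\psi^\si=\psi$. The ratios of the eigenvalues are $r$-th roots of unity, so an element that fixes two of them fixes all. As $\cG_\theta$ is abelian, its image has a regular orbit and hence order at most $n$. On the other hand $\theta(1)/\psi(1)$ is the degree of the non-linear irreducible character $\R_{\w\bL}^{\w\bG}(\wh t\,)$. It is at least $n$, since the non-trivial irreducible characters of $G$ have degree at least $n$, see \cite{TZ1}. This proves (L4).

\smallskip\noindent\emph{Case 2: $(s^d)_{2'}$ is scalar.}
Let $D$ be the group generated by the standard field and graph automorphisms, so that $\w G\rtimes D$ induces $\Aut(G)$. By Kawanaka's multiplicity one theorem and the construction in \cite[\S4]{CS}, there is a $D$-invariant character $\Gamma$ of $G$, induced from a $p$-subgroup, with $\langle\Gamma,\w\theta|_G\rangle=1$. Being separated is invariant under automorphisms. So we may assume that $\theta$ is the unique member of its $\w G$-orbit that occurs in $\Gamma$. Then
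\[ (\w G\rtimes D)_\theta=\w G_\theta\rtimes D_\theta. \]

By \cite{LS}, the irreducible characters of $\w G$ correspond to the functions $\Lambda$ from $\FF^\times$ to partitions with $\Lambda(a^{\epsilon q})=\Lambda(a)$ and $\sum_a|\Lambda(a)|=n$. The support of $\Lambda$ is the set of eigenvalues of the semisimple label. These characters are rational combinations of Deligne--Lusztig characters. The formula for them shows that $\wh z$ translates $\Lambda$ by $z$, and that $\Lambda^\si(a^k)=\Lambda(a)$.

Let $\Lambda$ belong to $\w\theta$, and let $Y\geq Z_1$ be the finite group of all translations fixing $\Lambda$. Let $a_0$ be the $2'$-part of one eigenvalue of $s$. For $\si\in J$ put $z_\si=a_0^{k-1}$. By assumption each eigenvalue $a$ of $s$ satisfies $a_{2'}\in a_0Z_1$, hence $a^k\in az_\si Z_1$. As $\Lambda^\si$ is $Z_1$-invariant, it is the translate of $\Lambda$ by $z_\si$. So $\si$ stabilises the $\w G$-orbit of $\theta$ if and only if $z_\si\in ZY$.

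Let $\si\in J_\theta$ have components $\tau_r\in J_r$. Then $z_{\tau_r}=(z_\si)_r\in ZY$, so $\tau_r$ stabilises the orbit. For $r\neq p$ it also fixes $\Gamma$, and therefore $\theta$. With Lemma \ref{defining} we get (S1).

Now let $\si\in(J_r)_\theta$, where by that lemma we may assume $r\neq p$. Lemma \ref{multone}, applied to $\Gamma$, shows that $\delta_\si$ is trivial on $D_\theta$. Since $z_\si\in ZY$ is an $r$-element, $\w\theta^\si=\wh z\w\theta$ for an $r$-element $z\in Z$. So $\si$ multiplies the Clifford correspondent of $\w\theta$, which extends $\theta$ to $\w G_\theta$, by the restriction of $\wh z$. Thus $\delta_\si$ is trivial on $\w G_\theta$ as well. This proves (S2).
\end{proof}

All cases of the criterion are now covered.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that some admissible quadruple has no good pair, and take $(A,N,\chi,g)$, $X_1$ and $\theta$ as in Theorem \ref{criterion}. The character $\theta$ is faithful and not separated. By Lemma \ref{nonlie}, the group $X_1$ is a quotient of some $G$ as in \ref{lie}. Since automorphisms of $X_1$ lift to $G$, the inflation of $\theta$ is not separated either. It descends by Propositions \ref{notA} and \ref{typeA}. Then Proposition \ref{descent} provides a reduction, contrary to Theorem \ref{criterion}(i). So every admissible quadruple has a good pair.

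Now let $A$ be any finite group and $\chi\in\Irr(A)$, and let $(x,\zeta)$ be good for $(A,A,\chi,1)$. By (G1) we have $\QQ_{c(\chi)}\subseteq\QQ(\zeta)$. The conjugates of $\zeta$ over $\QQ(\chi)$ lie in its $\cS(\chi)$-orbit. Hence (G3) gives
\[ |\QQ_{c(\chi)}:\QQ(\chi)|\leq|\QQ(\zeta):\QQ(\chi)|\leq d(\chi,x,\zeta)\leq\chi(1).\qedhere \]
\end{proof}

\end{document}
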